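\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\C{{\mathcal C}}
\def\OO{{\mathcal O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Arithmetic and symmetric surfaces which bound hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a closed surface covering a given arithmetic hyperbolic 2-orbifold, we show that the degree of the cover alone decides whether the surface is the totally geodesic boundary of a compact orientable hyperbolic 3-manifold. We deduce that every closed hyperbolic surface with integer traces is such a boundary.

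We also show that a finite group action on a surface of genus $>1$ which extends over some compact 3-manifold extends over a hyperbolic one with totally geodesic boundary. This solves a problem of Zimmermann.
\end{abstract}

\section{Introduction}

A basic question about a symmetric surface is which 3-manifolds can carry its symmetries. For $\R^3$, the maximum orders of extendable actions were found by Wang, Wang, Zhang and Zimmermann \cite{WWZZ}. In genus $>1$ a finite group action preserves a hyperbolic metric, and the geometric form of the question asks for a compact hyperbolic 3-manifold having the surface as its whole, totally geodesic, boundary. Earlier results are of two kinds.

(1) Surfaces with a given metric: (i) The surfaces which bound in this way form a countable dense subset of moduli space, \cite{Br} in 1986 and \cite{FS} in 1997. (ii) Every arithmetic surface embeds totally geodesically in a hyperbolic 3-manifold, and it bounds if it has a fixed point free orientation-reversing isometric involution, \cite{KRS} in 2018. Closing a boundary component by such an involution is also the method of \cite{LR} and \cite{CK}. (iii) All quasiplatonic surfaces embed \cite{Z2}, and some families, such as the Accola--Maclachlan surfaces, bound \cite{Fe}. The bounding results in (ii) and (iii) depend on a symmetry of the individual surface. A finite cover need not inherit that symmetry, and need not extend over the 3-manifold.

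(2) Surfaces with a given action: (i) Many large actions extend over hyperbolic 3-manifolds built from polyhedra, \cite{GZ} in 1995. (ii) Zimmermann \cite{Z1} posed the problem of showing that every action which extends over some compact 3-manifold extends over a hyperbolic one. He showed that the Hurwitz actions of $PSL_2(q)$ with $q\le1000$ do so exactly when $q\neq7,27$, and proposed that this holds for all $q$.

In this paper we treat arithmetic surfaces without assuming any symmetry of the surface, and we settle both questions in (2)(ii). Until Section \ref{Sec:higher}, manifolds and orbifolds are oriented, and covers and group actions preserve orientations, unless we say otherwise.

\begin{definition}
A {\it geodesic manifold} is a compact hyperbolic 3-manifold with totally geodesic boundary. A closed connected hyperbolic surface {\it bounds geometrically} if it is isometric to the whole boundary of a geodesic manifold. An orbifold cover is {\it smooth} if its total space is a manifold.

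An action of a finite group on a closed surface $\Sigma$ {\it bounds} if it extends to a smooth action on a compact 3-manifold $M$ with $\partial M=\Sigma$. It {\it bounds geometrically} if $M$ can be taken to be a geodesic manifold on which the group acts by isometries.
\end{definition}

Our main results are about arithmetic surfaces.

\begin{theorem}\label{degree}
Let $B$ be a closed arithmetic hyperbolic 2-orbifold. There is an integer $m(B)>0$ such that a connected smooth cover of $B$ of finite degree $d$ bounds geometrically if and only if $m(B)$ divides $d$. If $B$ has an orientation-reversing isometry, then $m(B)$ divides $2d$ for every such cover.
\end{theorem}

In particular, if an arithmetic surface bounds geometrically, so do all its finite covers. If it has an orientation-reversing isometry, all its covers of even degree bound geometrically.

We say that $\HH^2/\Gamma$ has {\it integer traces} if all matrices in the preimage of $\Gamma$ in $SL_2(\R)$ have trace in $\Z$.

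\begin{theorem}\label{integer}
(1) Every closed hyperbolic surface with integer traces bounds geometrically.

(2) More generally, let $B=\HH^2/\Delta$ be a closed arithmetic 2-orbifold with an orientation-reversing isometric involution $r$ which fixes no cone point. Suppose that $r$ has no fixed point at all, or that $\Delta$ is derived from a quaternion algebra. Then every connected smooth finite cover of $B$ bounds geometrically.
\end{theorem}

\begin{remark}
The surfaces in (1) are all the smooth finite covers, congruence or not, of the compact Shimura curves given by maximal quaternion orders over $\Q$. We do not determine $m(B)$ for every $B$, and so we do not decide whether all arithmetic surfaces bound geometrically.
\end{remark}

For group actions we have the following results. A {\it turnover} is a sphere with three cone points. A hyperbolic surface is {\it quasiplatonic} if it is a regular cover of a turnover, and a {\it Hurwitz action} is one whose quotient is the $(2,3,7)$ turnover.

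\begin{theorem}\label{action}
(1) A finite group action on a closed surface of genus $>1$ bounds geometrically if and only if it bounds.

(2) Every Hurwitz action of $PSL_2(q)$ with $q\ne7,27$ bounds geometrically.

(3) A connected smooth finite cover of a hyperbolic turnover bounds geometrically if it has an even number of points over each cone point. This applies to every quasiplatonic surface whose automorphism group has non-cyclic Sylow $2$-subgroups.
\end{theorem}

The paper is organized as follows.

In Section \ref{Sec:preliminary} we introduce a cobordism group and collect the facts we need about arithmetic groups and finite groups.

In Section \ref{Sec:surface} we show that a cover of degree $d$ of an arithmetic surface is cobordant to $d$ copies of that surface. For cyclic covers we cut and reglue 3-manifolds along surfaces perpendicular to the boundary. The general case is reduced to the cyclic one by Burnside groups and profinite malnormality.

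In Section \ref{Sec:orbifold} we pass to orbifolds and prove Theorem \ref{degree} and Theorem \ref{integer}.

In Section \ref{Sec:action}, which is independent of Sections \ref{Sec:surface} and \ref{Sec:orbifold}, we prove Theorem \ref{action}.

In Section \ref{Sec:higher} we give an unoriented result in all dimensions.

\section{Preliminaries}\label{Sec:preliminary}

Write $\overline X$ for $X$ with the opposite orientation. Let $\Omega$ be the abelian group generated by the oriented isometry classes $[X]$ of closed hyperbolic surfaces, with the relations
$$[X\sqcup Y]=[X]+[Y],\qquad [\overline X]=-[X],\qquad [\partial M]=0\ \text{ for geodesic manifolds }M.$$

\begin{lemma}\label{cobordism}
(1) A connected surface $\Sigma$ bounds geometrically if and only if $[\Sigma]=0$.

(2) If $Y$ is a union of boundary components of a geodesic manifold and has a fixed point free orientation-reversing isometric involution, then $[Y]=0$.
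\end{lemma}

\begin{proof}
(1) If $[\Sigma]=0$, then for some possibly disconnected $M$ the equality $[\Sigma]=[\partial M]$ follows from the first two relations alone. So the components of $\partial M$, except one copy of $\Sigma$, can be matched in pairs by orientation-reversing isometries. Glue these pairs and keep the component containing $\Sigma$. The converse is clear.

(2) Double the manifold along its other boundary components. The new boundary is $Y\sqcup\overline Y$. Then glue $\overline Y$ to itself by the involution.
\end{proof}

For arithmetic groups, see \cite{MR}. A commensurability class of cocompact arithmetic Fuchsian groups is given by an anisotropic ternary quadratic form $f$ over a totally real field $k$, of signature $(2,1)$ at one real place and definite at the others. Its commensurator is the group $\C$ of isometries of $\HH^2$ which lie in $O(f,k)$. We call these isometries {\it rational}, and write $\C^+$ for the orientation-preserving ones.

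There is $a\in k$ such that $f\perp\langle a\rangle$ defines a class of cocompact arithmetic Kleinian groups \cite[Proposition 5.1 and its proof]{KRS}. We fix it. Then $\C^+$ acts on $\HH^3\supset\HH^2$, preserves each side of $\HH^2$, and commensurates these Kleinian groups. Each Fuchsian group in our class lies in one of them \cite[Proposition 2.1]{KRS}.

The axis $\ell\subset\HH^2$ of a hyperbolic element of $\C^+$ is orthogonal to a vector of $k^3$. So the reflection in $\ell$ is rational, and so is the reflection in some line perpendicular to $\ell$. The plane of $\HH^3$ perpendicular to $\HH^2$ along $\ell$ is defined over $k$. Hence its stabilizer in each of our Kleinian groups acts cocompactly on it.

\begin{lemma}\label{separable}
Let $\Lambda$ be a cocompact lattice in $\mathrm{Isom}^+(\HH^n)$, $n=2,3$, and let $H<\Lambda$ be finitely generated and torsion free.

(1) Each compact subset of $\HH^n/H$ embeds in $\HH^n/\Lambda'$ for some finite index subgroup $\Lambda'<\Lambda$ containing $H$.

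(2) If $H$ is cyclic or a closed surface group, then $\Lambda'$ can be chosen torsion free.
\end{lemma}

\begin{proof}
Finitely generated subgroups of $\Lambda$ are separable \cite{Sc,Ag}, and (1) is Scott's form of this property. For (2) we argue as in \cite{KRS}. The closure of $H$ in the profinite completion $\widehat\Lambda$ is $\widehat H$, which has finite cohomological dimension and so is torsion free. The $\widehat\Lambda$-conjugates of the nontrivial torsion elements of $\Lambda$ form a compact set missing $\widehat H$. Some open subgroup containing $\widehat H$ also misses this set.
\end{proof}

So each closed arithmetic surface $\HH^2/\Gamma$ embeds in a closed manifold $\HH^3/\Lambda$, with $\Lambda$ in the class fixed above.

Subgroups $H_0,\dots,H_s$ of $G$ form a {\it malnormal family} if $H_i\cap gH_jg^{-1}\ne1$ implies $i=j$ and $g\in H_i$. The fundamental group of a geodesic manifold is word hyperbolic and virtually compact special \cite{Ag}. Its boundary subgroups form a malnormal family of quasiconvex subgroups.

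\begin{theorem}[Haglund--Wise \cite{HW}; Wilton--Zalesskii {\cite[Corollary 3.4]{WZ}}]\label{malnormal}
Let $G$ be torsion free, word hyperbolic and virtually compact special. Then its quasiconvex subgroups are separable. The closures of a malnormal family of quasiconvex subgroups form a malnormal family in $\widehat G$.
\end{theorem}

For a finite group $Q$, let $A(Q)$ be the Burnside group of formal differences of finite $Q$-sets. The number $|y^P|$ of fixed points of a subgroup $P$ extends linearly to all $y\in A(Q)$. A group is {\it $p$-perfect} if it has no quotient of order $p$. We write $\Z_{(p)}$ for the localization of $\Z$ at the prime $p$. The next lemma goes back to Dress \cite{Dr}.

\begin{lemma}\label{Burnside}
(1) Every conjugation invariant $\Z_{(p)}$-valued function on the $p$-perfect subgroups of $Q$ has the form $P\mapsto|y^P|$ with $y\in A(Q)\otimes\Z_{(p)}$.

(2) If this function is zero, then $y$ is a $\Z_{(p)}$-linear combination of elements $Q/K'-p\cdot Q/K$, where $K'$ is normal of index $p$ in $K$.
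\end{lemma}

\begin{proof}
A $p$-perfect group fixing a point of $Q/K$ acts on the fibre in $Q/K'$ through $\Z_p=\Z/p\Z$, hence trivially. So the elements in (2) give the zero function.

For $p$-perfect $P$, let $K_P/P$ be a Sylow $p$-subgroup of $N_Q(P)/P$. Every subgroup $K$ has a normal $p$-perfect subgroup $P$ of $p$-power index. It is then joined to a conjugate of $K_P$ by a chain of normal inclusions of index $p$. So modulo the elements in (2), the sets $Q/K_P$ span $A(Q)$.

A $p$-perfect group has a fixed point in $Q/K_P$ only if it is conjugate into $P$. Also $|(Q/K_P)^P|=[N_Q(P):K_P]$ is prime to $p$. The matrix of fixed point numbers is therefore triangular and invertible over $\Z_{(p)}$, which gives both statements.
\end{proof}

For a finite group $K$, the group $H_2(K;\Z)$ is the bordism group of closed surfaces with a principal $K$-bundle. A commuting pair $(a,z)$ in $K$ defines a bundle over the torus. By Schur's theorem, for the symmetric group $S_d$ this homology is zero when $d\le3$ and has order $2$ when $d\ge4$.

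\begin{lemma}\label{torus}
Let $d\ge4$, $z=(13)(24)$ and $a=(12)(34)a'$, where $a'$ is a product of $j\geq0$ disjoint transpositions of the other letters. Then the torus $(a,z)$ generates $H_2(S_d;\Z)$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be the standard basis of the first $\Z_2$-cohomology of the torus. The associated $\R^d$-bundle has total Stiefel--Whitney class $(1+\alpha)^{j+1}(1+\beta)(1+\alpha+\beta)$. So $w_2=\alpha\beta\neq0$.
\end{proof}

\section{Covers of arithmetic surfaces}\label{Sec:surface}

In this section we first describe a way of regluing surfaces, and give an example in which its effect on $\Omega$ can be seen directly. Then we show that the effect does not depend on the ambient surface, and apply this to covers. Cutting and regluing along totally geodesic hypersurfaces is familiar from \cite{GPS}.

We fix the commensurability class. Let $X$ be a finite disjoint union of closed surfaces in it, and let $c\subset X$ be a finite union of disjoint oriented simple closed geodesics. An isometry between such systems of curves is {\it rational} if it preserves their orientations and lifts, on each component, to an element of $\C^+$.

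A {\it regluing} is a triple $(X,c,\varphi)$, where $\varphi:c\to c$ is rational and has finite order. Let $X^\varphi$ be obtained by cutting along $c$ and gluing the left bank to the right bank by $\varphi$. The {\it defect} of the regluing is $[X^\varphi]-[X]$. Two regluings are {\it equivalent} if a rational isometry between their curve systems conjugates one map to the other.

\begin{example}\label{swap}
Let $\ell$ be the axis of a simple closed geodesic of $\HH^2/\Gamma$, and let $s$ be a rational reflection in a line perpendicular to $\ell$. Put $X=\HH^2/\Gamma\sqcup\HH^2/s\Gamma s$, so that $[X]=0$. Let $c$ consist of the two images of $\ell$, and let $\varphi$ exchange them by the identity of $\ell$.

The reflection $s$ induces an orientation-reversing involution of $X$. It exchanges the two components, takes left banks to left banks, and commutes with $\varphi$. So it passes to $X^\varphi$. There it exchanges the two reglued geodesics, and has no fixed point.
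\end{example}

The following lemma is a combination argument of a standard kind; compare \cite{BC}.

\begin{lemma}\label{embed}
Let $Y$ be a closed hyperbolic surface, possibly disconnected, with a finite union $e$ of disjoint simple closed geodesics. There is $L>0$ with the following property.

Let $F$ be a compact hyperbolic surface with geodesic boundary, whose boundary lines in the universal cover are at distance at least $L$ from each other. Form $Z=Y\cup F$ by an isometry $\partial F\to e$. Suppose that a map from $Z$ to a closed hyperbolic 3-manifold $N$ is a totally geodesic isometric immersion on $Y$ and on $F$, with $F$ perpendicular to $Y$ along $e$. Then it lifts to an embedding in a finite, possibly disconnected, cover of $N$.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ so that distinct lifts of $e$ are more than $2\epsilon$ apart. Choose $L$ so that a half-space at distance at least $L/2$ from a plane projects orthogonally into the $\epsilon$-disk about the foot of their common perpendicular.

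We may assume that $Z$ is connected. Its universal cover $\widetilde Z$ is a tree of planes covering $Y$ and convex pieces covering $F$. Each piece embeds in $\HH^3$. For a plane $P$ and a lift $\ell\subset P$ of $e$, let $T(P,\ell)$ be the set of points of $\HH^3\setminus P$ whose projections to $P$ are within $\epsilon$ of $\ell$. For fixed $P$ these sets are disjoint.

We claim that all points of $\widetilde Z\setminus P$ lying beyond $\ell$ map into $T(P,\ell)$. This is clear for the convex piece $V$ attached at $\ell$. Let $P'$ be attached to $V$ at another line $\ell'$. The common perpendicular of $\ell$ and $\ell'$ is perpendicular to $P$ and $P'$. Its bisecting plane divides $\HH^3$ into half-spaces $D\supset P$ and $D'\supset P'$, with
$$D'\subset T(P,\ell),\qquad D\subset T(P',\ell').$$
So $P'$ and all sets $T(P',\ell'')$ with $\ell''\ne\ell'$ lie in $D'\subset T(P,\ell)$. The claim follows by induction on distance in the tree.

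By the claim $\widetilde Z\to\HH^3$ is injective. So $\pi_1(Z)$ injects into $\pi_1(N)$, and $Z$ embeds in $\HH^3/\pi_1(Z)$. Now apply Lemma \ref{separable}(1).
\end{proof}

\begin{proposition}\label{local}
Equivalent regluings have the same defect. Moreover, for every regluing, $X^\varphi$ is a union of boundary components of a geodesic manifold.
\end{proposition}

\begin{proof}
Consider two equivalent regluings and a pair of corresponding curves. After a rational conjugation, the two surface groups contain the same element representing these curves, and so does their intersection. Taking one such intersection for each pair gives a third regluing which maps to both. So it suffices to compare $(X,c,\varphi)$ with $(X',c',\varphi')$, where a local isometry $X'\to X$ maps $c'$ homeomorphically to $c$ and carries $\varphi'$ to $\varphi$.

Embed each component of $X$ in a closed 3-manifold as in Section \ref{Sec:preliminary}, and let $N$ be the disjoint union of these. Take $L$ from Lemma \ref{embed} for $(X\sqcup X',c\sqcup c')$.

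We first construct a symmetric surface perpendicular to $X$ along $c$. Let $c_1,\dots,c_m$ be a cycle of components under $\varphi$, with $c_j\subset\HH^2/\Gamma_j\subset\HH^3/\Lambda_j$. Let $\gamma\in\Gamma_1$ represent $c_1$, let $\ell$ be its axis, and let $\Pi$ be the plane perpendicular to $\HH^2$ along $\ell$. Lift $\varphi^{j-1}:c_1\to c_j$ to $t_j\in\C^+$, with $t_1=1$. Lift $\varphi^m$ to a rational translation $z$ along $\ell$. Then $z^n\in\langle\gamma\rangle$ for some $n>0$.

The elements of $\bigcap_jt_j^{-1}\Lambda_jt_j$ which preserve $\Pi$ and its orientation form a cocompact lattice on $\Pi$ containing $\gamma$. By Lemma \ref{separable}, it has a finite index subgroup containing $\gamma$ under which distinct translates of $\ell$ are at least $L$ apart. Let $E$ be the intersection of the conjugates of this subgroup by $1,z,\dots,z^{n-1}$. Then $E$ contains $\gamma$ and is normalized by $z$.

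Let $\widehat F$ be the disjoint union of the closed surfaces $t_j\Pi/t_jEt_j^{-1}$, over all $j$ and all cycles. It immerses in $N$ and contains a copy of $c$. The maps $t_{j+1}t_j^{-1}$ and $zt_m^{-1}$ give an isometry $\Phi$ of $\widehat F$ extending $\varphi$. Cut $\widehat F$ along $c$ to get a surface $F$ with boundary $c^+\sqcup c^-$. Here $F$ lies above $X$ near $c^+$ and below $X$ near $c^-$. The isometry $\Phi$ preserves $c^+$, $c^-$, and the orientation of $F$ given by the direction of $c$ and the upward normal of $X$.

Attach $c^+$ to $c\subset X$ and $c^-$ to $c'\subset X'$. By Lemma \ref{embed}, the complex $X\cup F\cup X'$ embeds in a finite cover of $N$. Cut this cover along $X$ and $X'$. We get a geodesic manifold with boundary
$$X\sqcup\overline X\sqcup X'\sqcup\overline{X'}.$$
In it $F$ is properly embedded, and meets the boundary perpendicularly, in the first and last terms only. Cut along $F$ and glue the left side to the right side by $\Phi$. The right-angled corners fit together in pairs, so the result is an oriented geodesic manifold. Its boundary is
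$$X^\varphi\sqcup\overline X\sqcup X'\sqcup\overline{(X')^{\varphi'}}.$$
This proves both statements.
\end{proof}

\begin{proposition}\label{cyclic}
If $\Sigma'\to\Sigma$ is a regular cover of prime degree $p$ between connected closed arithmetic surfaces, then $[\Sigma']=p[\Sigma]$.
\end{proposition}

\begin{proof}
In Example \ref{swap} we have $[X^\varphi]=0$, by Proposition \ref{local} and Lemma \ref{cobordism}(2). So its defect is zero. Any regluing in which $c$ has two components and $\varphi$ is an involution exchanging them is equivalent to such an example. Hence it has defect zero too.

A nonzero class in $H^1(\Sigma;\Z_p)$ is dual to a simple closed geodesic. So $\Sigma'$ is obtained from $p$ copies of $\Sigma$ by regluing the copies of that geodesic with a $p$-cycle. Write the cycle as a product of transpositions and perform them one at a time. All intermediate surfaces are covers of $\Sigma$, and each step has defect zero.
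\end{proof}

\begin{proposition}\label{transfer}
If $\Sigma$ is a connected closed arithmetic surface and $\Sigma'\to\Sigma$ is any cover of finite degree $d$, then $[\Sigma']=d[\Sigma]$.
\end{proposition}

\begin{proof}
Cutting a closed 3-manifold along $\Sigma$ gives a connected geodesic manifold $M$ whose boundary components $\Sigma_0=\Sigma,\dots,\Sigma_s$ are all arithmetic. Put $G=\pi_1(M)$ and $H_i=\pi_1(\Sigma_i)$. Let $J$ be the $H_0$-set defining $\Sigma'$. By separability, $G$ has a finite index normal subgroup $U$ such that $U\cap H_0$ acts trivially on $J$.

There is a finite quotient $Q$ of $G$, with kernel in $U$, in which the images $H_i'$ and $U'$ have the following properties. For $h\in H_0'\setminus U'$ and $q\in Q$:

(i) if $qhq^{-1}\in H_0'$, then $q\in H_0'U'$;

(ii) $qhq^{-1}\notin H_i'$ for $i>0$.

\noindent Indeed, the pairs $(q,h)\in\widehat G\times(\widehat H_0\setminus\widehat U)$ whose images in $Q$ violate (i) or (ii) form a compact set. These sets decrease as the kernel decreases. Their intersection is empty by Theorem \ref{malnormal}, so one of them is empty.

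Fix a prime $p$. For a $p$-perfect $P<Q$ put
$$\psi(P)=\begin{cases}|J^{P_0}|-d&\text{if $P$ is conjugate to a subgroup $P_0<H_0'$,}\\0&\text{otherwise.}\end{cases}$$
If $P<U'$, the value is $0$ for every choice. If not, two choices of $P_0$ are conjugate by an element of $H_0'U'$, by (i), and so have equally many fixed points in $J$. Thus $\psi$ is well defined. By (ii) it vanishes on the $p$-perfect subgroups of $H_i'$ for $i>0$.

By Lemma \ref{Burnside}(1), $\psi(P)=|y^P|$ for some $y\in A(Q)\otimes\Z_{(p)}$. Let
$$\nu_i:A(H_i')\otimes\Z_{(p)}\longrightarrow\Omega\otimes\Z_{(p)}$$
send a finite set to the class of the corresponding cover of $\Sigma_i$. Every finite $Q$-set defines a cover of $M$, so $\sum_i\nu_i(y|_{H_i'})=0$.

By Lemma \ref{Burnside}(2) and Proposition \ref{cyclic}, the value of $\nu_i$ depends only on the fixed point numbers of $p$-perfect subgroups. Hence the terms with $i>0$ vanish, and the term with $i=0$ equals $[\Sigma']-d[\Sigma]$. This element of $\Omega$ vanishes after localization at every prime, so it is zero.
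\end{proof}

\begin{proposition}\label{reglue}
Every regluing has defect zero.
\end{proposition}

\begin{proof}
By Proposition \ref{local} we may use any equivalent regluing. So we may put the curves on separate components and treat one cycle $c_1,\dots,c_m$. Let $\gamma$ and $z$ be as in the proof of that proposition. They generate an infinite cyclic group $\langle z_0\rangle$.

The finitely many conjugates of $\Gamma_1$ by powers of $z_0$ intersect in a lattice normalized by $z_0$ and containing $\gamma$. So $z_0$ lies in a lattice of our class. By Lemma \ref{separable}, it represents a simple closed geodesic on a closed arithmetic surface $Y_0$, and $\gamma$ represents a simple closed geodesic on a finite cover $Y$ of $Y_0$.

Let $X$ consist of $m$ copies of $Y$. Let $\varphi$ permute the copies of this geodesic cyclically, with return map $z$. This regluing is equivalent to the given one. Now $X$ and $X^\varphi$ are covers of $Y_0$ of the same degree, and Proposition \ref{transfer} applies.
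\end{proof}

\section{Covers of arithmetic orbifolds}\label{Sec:orbifold}

In this section we first construct bounding covers of every possible degree for the orbifolds of Theorem \ref{integer}(2). Then we show that covers of the same degree have the same class, and prove Theorem \ref{degree} and Theorem \ref{integer}.

A smooth cover of degree $d$ of a 2-orbifold $B$, possibly disconnected, is given by a monodromy homomorphism to $S_d$. The smoothness condition is that a loop around a cone point of order $n$ goes to a product of $d/n$ disjoint $n$-cycles. All such permutations are conjugate.

\begin{example}\label{double}
Let $B$ and $r$ be as in Theorem \ref{integer}(2), and let $d$ be divisible by all cone orders. We construct a smooth cover $X$ of degree $d$ with $[X]=0$.

The surface $B/r$ has its cone points in its interior. Cut it along disjoint one-sided curves until it is orientable. The preimages of these curves and the fixed curves of $r$ divide $B$ into two connected pieces $R$ and $rR$. Both have negative orbifold Euler characteristic, so we may take the curves to be disjoint simple closed geodesics. On each of them, $r$ is the identity or the rotation by half its length.

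Translation by half the length of such a curve $b$ is rational. If $r$ rotates $b$, compose a lift of $r$ with the reflection in the axis. Otherwise $\Delta$ is derived from a quaternion algebra, and $b$ is represented by a quaternion $x$ of norm $1$ and trace $>2$. Then $(1+x)^2=(2+\mathrm{tr}\,x)x$, so $1+x$ gives the required element of $\C^+$.

The group $\pi_1(R)$ is a free product of cyclic groups, so $R$ has a smooth cover $\widetilde R$ of degree $d$. Lift $r|_{\partial R}$ to an isometry $g_0$ of $\partial\widetilde R$ preserving each component. Glue $\widetilde R$ to its mirror image by $g_0$. The result is a smooth cover $X$ of $B$ of degree $d$.

If we glue instead by the rotation of each component of $\partial\widetilde R$ through half its own length, we get a surface $X'$. Exchanging the two halves is a fixed point free orientation-reversing involution of $X'$. On a curve over $b$, the two gluings differ by a multiple of half the length of $b$. So $X'=X^\varphi$ for a regluing. By Propositions \ref{reglue} and \ref{local} and Lemma \ref{cobordism}(2), $[X]=[X']=0$.
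\end{example}

A {\it twist} of a cover of $B$ is the following operation. Take a nonseparating simple closed curve in $B$ missing the cone points, and reglue along its preimage by a covering automorphism of that preimage. The curve is isotopic to a simple closed geodesic. So, for arithmetic $B$, twists do not change the class in $\Omega$, by Proposition \ref{reglue}.

The next lemma uses the stabilization arguments of Livingston \cite{Li} and Dunfield--Thurston \cite{DT}. We need a bound which is independent of the number of cone points.

\begin{lemma}\label{stable}
For each $d$ there is $g(d)$ such that, if the underlying surface $|B|$ has genus at least $g(d)$, then any two smooth covers of $B$ of degree $d$ are related by twists.
\end{lemma}

\begin{proof}
Pulling a cover back by a nonseparating Dehn twist is a twist. In genus at least two, these Dehn twists generate the mapping class group fixing the marked points and the boundary \cite{FM}. So we may use such homeomorphisms freely.

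Call a one-holed torus over which the cover is trivial a {\it trivial handle}. Any subsurface of genus $g\geq d!$ contains based loops $x_1,\dots,x_g$ such that all products $x_{i+1}\cdots x_j$ are homotopic to nonseparating simple curves. Two of the products $1,x_1,x_1x_2,\dots$ have the same monodromy. So some nonseparating curve has trivial monodromy. A twist along it makes the monodromy of a dual curve trivial too. Thus twists inside the subsurface produce a trivial handle.

Join the cone points to a base point by arcs with disjoint interiors, and produce a trivial handle away from this star. Take a simple loop which starts at one cone point, otherwise misses the star, and runs once through the handle. A twist in the handle gives this loop any monodromy we like. Pushing the cone point along the loop then conjugates its monodromy by any prescribed permutation, and leaves the other cone points unchanged. Repeating this, we make the two covers agree over a disk $D$ containing all cone points.

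Outside $D$, make all but $d!$ handles trivial in each cover. After a homeomorphism these are the same handles for both. What remains is a pair of covers of a one-holed surface of genus $d!$, identified over its boundary. The number of such pairs depends only on $d$. So it suffices to show that each pair becomes related by twists after enough trivial handles are added.

The pair defines a class in $H_2(S_d;\Z)$. Two twists turn a trivial handle into the torus of Lemma \ref{torus}, so we may assume this class is zero. Then the two covers extend over a connected cobordism relative to the boundary. It has a handle decomposition with only 1-handles and 2-handles. The middle surface is obtained from either end by attaching the same number of tubes, with trivial monodromy around each tube. Twists around the tubes turn them into trivial handles, as required.
\end{proof}

\begin{proposition}\label{same}
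Two smooth covers $X$, $X'$ of a closed arithmetic 2-orbifold $B$ with the same finite degree $d$ satisfy $[X]=[X']$.
\end{proposition}

\begin{proof}
Fix a prime $p$. We first find a connected orbifold cover $B_1\to B$ of degree $n$ prime to $p$ with $|B_1|$ of genus at least $g(d)$.

Let $Y\to B$ be a connected smooth regular cover, of genus $g$. For a large prime $l\neq p$, let $Y_l\to Y$ be the cover with group $H_1(Y;\Z_l)$. Let $S$ be a Sylow $p$-subgroup of the deck group of $Y_l\to B$, and put $B_1=Y_l/S$. The group $S$ acts faithfully on $Y$, so its order is bounded independently of $l$. It also acts faithfully on $H_1(Y;\Z_l)$. Hence a nontrivial element of $S$ fixes at most $l^{2g-1}$ points over each of its fixed points in $Y$. Since $\chi(Y_l)=l^{2g}(2-2g)$, the Riemann--Hurwitz formula shows that the genus of $|B_1|$ tends to infinity with $l$.

Restrict the two monodromies to $\pi_1(B_1)$. The resulting smooth covers $X_1,X_1'$ of $B_1$ have degree $d$, and are unbranched covers of $X,X'$ of degree $n$. By Proposition \ref{transfer} and Lemma \ref{stable},
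$$n[X]=[X_1]=[X_1']=n[X'].$$
So the order of $[X]-[X']$ is finite and prime to every $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
The degrees of smooth covers of $B$ generate a subgroup $d_0\Z$. By Proposition \ref{same}, the class of a cover is an additive function of its degree. It extends to a homomorphism $d_0\Z\to\Omega$. Let $m(B)\geq0$ generate the kernel. By Lemma \ref{cobordism}(1), a connected cover of degree $d$ bounds geometrically exactly when $d\in m(B)\Z$.

Let $\HH^2/\Gamma$ be a smooth cover and $s$ a rational reflection. The surface $Y=\HH^2/(\Gamma\cap s\Gamma s)$ has an orientation-reversing isometry, so $2[Y]=0$. Hence $m(B)>0$.

Finally, suppose that $B$ has an orientation-reversing isometry and $X$ is a cover of degree $d$. Then $\overline X$ is also a cover of degree $d$. So $2[X]=0$, and $m(B)$ divides $2d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integer}]
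(2) This follows from Example \ref{double}, Proposition \ref{same} and Lemma \ref{cobordism}(1).

(1) By Takeuchi's theorem \cite{Ta}, a cocompact Fuchsian group with integer traces has finite index in $\Delta=\mathfrak O^1/\pm1$. Here $\mathfrak O$ is a maximal order in an indefinite quaternion division algebra over $\Q$, and $\mathfrak O^1$ is its group of units of norm $1$. By Eichler's theorem, $\mathfrak O$ has a unit of norm $-1$ \cite[Chapter III]{Vi}. These units induce an orientation-reversing isometric involution $r$ of $\HH^2/\Delta$.

If $r$ had a fixed point, some unit $x$ of norm $-1$ would act on $\HH^2$ as a reflection. Then $x$ would have trace $0$, so $x^2=1$ and $x\neq\pm1$. This is impossible in a division algebra. So (2) applies.
\end{proof}

\section{Finite group actions}\label{Sec:action}

In this section we first construct topological extensions for covers of turnovers. Then we show that any topological extension can be made hyperbolic, and prove Theorem \ref{action}. Ending singular axes at dihedral points is a device used in \cite{GZ,Z1}.

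\begin{example}\label{turnover}
Let a finite group $K$ act on a finite set $J$, and call a subgroup {\it free} if it acts freely on $J$. Let $T$ be a hyperbolic turnover and $\rho:\pi_1(T)\to K$ a homomorphism. Suppose that:

(i) the loop around each cone point, of order $n$ say, goes to a product of two involutions which are conjugate in $K$ and generate a free dihedral group of order $2n$;

(ii) $H_2(K;\Z)$ is generated by tori $(a,z)$ with $\langle a\rangle$ free of order $2$.

At one end of $T\times[0,1]$, continue each singular arc to a vertex of type $(2,2,n)$. Join the two new edges of order $2$ at that vertex to form a loop. By (i), $\rho$ extends over a regular neighborhood of $T$ and this graph. Its other boundary component is a nonsingular surface of genus $3$.

By (ii), we can add disjoint solid tori with cores of order $2$ so that the nonsingular boundary represents $0$ in $H_2(K;\Z)$. Fill this boundary with a connected 3-manifold over which the $K$-bundle extends. We obtain a compact connected orbifold $\OO$ with $\partial\OO=T$, and an extension of $\rho$ which maps each local group isomorphically to a free subgroup.
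\end{example}

We use three known results. A compact 3-manifold other than a ball is {\it simple} if it is irreducible and boundary-irreducible, and all its incompressible annuli and tori are boundary parallel.

(a) A compact connected 3-manifold without boundary spheres contains a knot with simple exterior \cite{My}.

(b) A simple manifold contains only finitely many isotopy classes of connected orientable incompressible, boundary-incompressible surfaces of each Euler characteristic. This is a consequence of Haken's normal surface theory, see \cite{Mat}.

(c) Let a compact connected 3-orbifold be finitely covered by a manifold. Suppose its boundary consists of at least one torus and a nonempty union $B$ of 2-orbifolds with $\chi<0$. Suppose it has no essential orientable 2-suborbifold with $\chi\ge0$ which is closed or has boundary in $B$. Then it has a finite volume hyperbolic structure in which the tori are cusps and $B$ is totally geodesic. Its Dehn fillings along long enough slopes, with prescribed cone orders on the cores, are hyperbolic with totally geodesic boundary. These are Thurston's hyperbolization and Dehn filling theorems for orbifolds, applied to the double along $B$, see \cite{BP,BMP}.

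The idea of attaching a piece to a simple manifold by a complicated map is that of \cite{La}.

\begin{proposition}\label{hyperbolize}
Let $\OO$ be a compact connected 3-orbifold whose boundary $B$ is connected, nonempty and has $\chi(B)<0$. Let $\rho:\pi_1(\OO)\to K$ be a homomorphism to a finite group which is injective on local groups. Then there is such a pair $(\OO',\rho')$, with the same restriction to the boundary, in which $\OO'$ is hyperbolic with totally geodesic boundary. The images of the local groups are unchanged up to conjugacy.
\end{proposition}

\begin{proof}
Remove tubular neighborhoods of the circle components of the singular set. Let $U$ be a regular neighborhood of the union of $B$ and the remaining singular set, and let $S$ be its frontier. The {\it meridians} of the singular edges cut $S$ into a pair of pants for each vertex and a copy $B^\circ$ of $B$ with disks about the cone points removed. So each component of $S$ has genus $>1$.

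By (a), remove a knot from the complement of $U$ to get a simple manifold $Z$. By (b), only finitely many curves on $S$ are boundary components of incompressible, boundary-incompressible planar surfaces in $Z$ with three or four boundary components. Reattach $U$ to $Z$ by a high power of a pseudo-Anosov map on each component of $S$, so that no meridian is one of these curves. There are finitely many homomorphisms from a surface group to $K$, so we can choose the power to preserve the $K$-bundle on $S$. Then $\rho$ passes to the new orbifold $\OO_1$.

Let $P\subset Z$ be an incompressible planar surface with essential boundary in $S$. We claim that $P$ is parallel into $S$ if it is an annulus, a pair of pants with a meridian in its boundary, or a four-holed sphere bounded by meridians. The first case holds because $Z$ is simple. In the other cases $P$ is boundary-compressible. A boundary compression yields annuli in the second case. In the third case it yields a pair of pants retaining two meridians, and possibly an annulus. Inductively these are all parallel into $S$. So $P$ can be isotoped into a collar of $S$, and is parallel into $S$ by \cite[Proposition 3.1]{Wa}.

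Suppose that $R\subset\OO_1$ is an essential suborbifold as in (c). Since $Z$ is simple, $R$ is not a nonsingular sphere, torus or disk. Isotope $R$ to meet $U$ in meridian disks and a collar of $\partial R$, and put $P=R\cap Z$. A compression of $P$ would either compress $R$ or give a sphere with exactly one cone point. The latter is excluded because $\rho$ is injective on local groups. So by the claim $P$ is parallel to a subsurface $P'\subset S$. There are three cases.

Case 1: $R$ is an annulus or a disk with one or two cone points. A curve of $\partial R$ is essential and nonperipheral in $B^\circ$. As $P'$ is an annulus or a pair of pants, it lies in $B^\circ$. Then $R$ is boundary parallel.

Case 2: $R$ is a sphere with two or three cone points. We have $P'\neq B^\circ$, since $\chi(B)<0$. So $P'$ surrounds a segment of an edge or a vertex, and $R$ bounds the quotient of a ball.

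Case 3: $R$ is a sphere with four cone points. Again $P'\neq B^\circ$, so $P'$ is a union of two pairs of pants along a meridian. The meridian disk gives a compression of $R$.

Each case is a contradiction, so (c) applies to $\OO_1$. On each boundary torus let $\mu$ be the original meridian and $\lambda$ a longitude. Fill along $\mu+j|K|\lambda$ with $j$ large, giving the core its original cone order, which is $1$ for the knot from (a). This slope has the same image in $K$ as $\mu$. So $\rho$ extends as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{action}]
(1) Suppose that the action of $K$ on $\Sigma$ extends over $M$, which we may take connected. Apply Proposition \ref{hyperbolize} to $M/K$. The $K$-cover of $\OO'$ is a geodesic manifold with an isometric action, and its boundary is $\Sigma$ with the given action. The converse is clear.

(2) By Macbeath \cite{Mac}, $q$ is $7$, a prime $\equiv\pm1\pmod 7$, or the cube of a prime $\equiv\pm2,\pm3\pmod7$. So for $q\ne7,27$ the characteristic is neither $3$ nor $7$. Elements of orders $3$ and $7$ in $K=PSL_2(q)$ are then inverted by involutions. All involutions are conjugate, and each lies in a Klein four group. This gives condition (i) of Example \ref{turnover} with $J=K$.

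The group $H_2(K;\Z)$ is trivial for $q=8$. For the other $q$ it has order $2$ and is detected by $SL_2(q)$. A Klein four group lifts there to a quaternion group, so its two generators define a nonzero torus. This gives (ii). Hence the action bounds, and (1) applies.

(3) Let $\Sigma\to T$ have degree $d$, and take $K=S_d$ acting on $d$ letters. For each cone order $n$, the number $2n$ divides $d$. So the dihedral group of order $2n$ acts freely on the letters, with any given product of $d/n$ disjoint $n$-cycles as a generating rotation. Fixed point free involutions are conjugate, so (i) holds. Lemma \ref{torus} gives (ii).

Apply Proposition \ref{hyperbolize} to Example \ref{turnover}. The cover of $\OO'$ of degree $d$ is a geodesic manifold. A turnover has only one hyperbolic structure, so the boundary of this manifold is isometric to $\Sigma$.

For the last statement, note that in a group with non-cyclic Sylow $2$-subgroups every cyclic subgroup has even index.
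\end{proof}

\section{A remark on higher dimensions}\label{Sec:higher}

If orientations are ignored, the argument of Proposition \ref{transfer} needs no regluing and works in every dimension. In this section manifolds need not be orientable.

\begin{theorem}
Let $\Sigma$ be a boundary component of a compact hyperbolic $(n+1)$-manifold $M$ with totally geodesic boundary, where $n\geq2$ and $\pi_1(M)$ is virtually compact special. Then every connected cover of $\Sigma$ of even degree is the whole totally geodesic boundary of a compact hyperbolic $(n+1)$-manifold. A connected cover of odd degree is such a boundary if and only if $\Sigma$ is.
\end{theorem}

\begin{proof}
Define $\Omega$ for unoriented hyperbolic $n$-manifolds, with $2[X]=0$ as the second relation. Lemma \ref{cobordism} holds without the conditions on orientation. By separability, each connected finite cover of a component of $\partial M$ is a boundary component of a finite cover of $M$. So if $Y'\to Y$ is a double cover between two such manifolds, its deck involution gives $[Y']=0=2[Y]$.

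This replaces Proposition \ref{cyclic} for $p=2$, which is the only prime needed. The proof of Proposition \ref{transfer} then gives $[\Sigma']=d[\Sigma]$ for every cover of degree $d$.
\end{proof}

\begin{remark}
The hypothesis holds for every two-sided totally geodesic closed surface embedded in a closed hyperbolic 3-manifold, arithmetic or not. By \cite{KRS} and \cite{BHW}, it also holds for every closed orientable arithmetic hyperbolic manifold of even dimension.
\end{remark}

\end{document}
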